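\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\title{The conformal Willmore functional: a non perturbative approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. We prove that a Riemannian three-sphere contains at least four conformal Willmore spheres, provided that the standard spheres have less energy than the catenoid and that an area bound holds. The area bound holds in positive curvature and for generic metrics. Both conditions hold when the $C^1$ distance from the round metric is at most $1/4$. In this energy range the number four is optimal. As an application we find four embedded conformal Willmore spheres of positive energy in $(\R^3,\delta+h)$, for an open and dense set of compactly supported $h$ in an explicit $C^1$ ball. The proof combines the gradient flow with the Borsuk--Ulam theorem.

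\bigskip
\centerline{{\bf AMS subject classification:} 53C42, 53C18, 53E40, 58E05.}

\section{Introduction}

This paper is about the existence and the number of critical points of the conformally invariant Willmore functional in a curved ambient space.

For a closed surface $\Sigma$ immersed in $\R^3$, with principal curvatures $k_1,k_2$ and mean curvature $H=k_1+k_2$, the classical Willmore functional is $W(\Sigma)=\int_\Sigma H^2/4\,d\mu$. Two of its properties matter here:

a) $W$ is M\"obius invariant, and its minimum $4\pi$ is attained exactly by the round spheres;

b) a surface with $W<8\pi$ is embedded \cite{LY}, and a critical sphere with $W<8\pi$ is round \cite{Br}.

\noindent In a Riemannian three-manifold $(M,g)$ its role is taken by the \emph{conformal Willmore functional}
$$I(\Sigma)=I_g(\Sigma):=\int_\Sigma\Big(\frac{H^2}{4}-k_1k_2\Big)d\mu=\frac12\int_\Sigma|\mathring A|^2d\mu ,$$
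where $\mathring A$ is the trace-free second fundamental form. It depends only on the conformal class of $g$ (\cite{Chen}, \cite{Wei}). We call $I$ the energy, and its critical points \emph{conformal Willmore surfaces}. The surfaces of zero energy are the totally umbilic ones. Small geodesic spheres have energy tending to zero, so minimization does not give critical points of positive energy.

The closest earlier results are perturbative. Mondino \cite{Mon} considered $(\R^3,\delta+\e h)$ with $h$ compactly supported. His Theorems 1.1 and 1.2 assert that one critical sphere exists for small $\e$, if the linearized traceless Ricci tensor is somewhere large compared with the $H^1$ norms of $h$ on planes. Carlotto and Mondino \cite{CM} considered $(S^3,g_0+\e h)$, with $g_0$ the round metric. They assert that one critical sphere exists for $|\e|<\bar\e(h)$, if $h$ is analytic or satisfies a nondegeneracy condition, and they leave the min-max approach to future work. We are not aware of a later result of that kind. The spheres of \cite{KMS} and \cite{MR} minimize a different functional, or minimize under an area or homotopy constraint. Those of \cite{IMM} are area-constrained. Tori in Berger spheres are studied in \cite{Ro}.

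Here the metric need not be close to a model. A \emph{sphere} is a smooth immersion $S^2\to S^3$, up to reparametrization. The \emph{standard spheres} $S_{p,\rho}$, with $p\in S^3$ and $0<\rho<\pi$, are the distance spheres of $g_0$. For a smooth metric $g$ on $S^3$ put
$$\Lambda(g):=\sup_{p,\rho}I_g(S_{p,\rho}).$$
We call $g$ \emph{tame} if the area is bounded along every sequence of spheres for which $I\le4\pi$ and, for each $m\geq0$, $|\nabla^mA|$ is uniformly bounded. This is a property of the conformal class.

\begin{thm}\label{main}
Let $g$ be a tame metric on $S^3$ with $\Lambda(g)<4\pi$. Then $(S^3,g)$ contains at least four conformal Willmore spheres with $I\le\Lambda(g)$. Moreover:
\begin{itemize}
\item[(i)] if the union of the totally umbilic spheres is not dense, there are at least four with $0<I\le\Lambda(g)$;
\item[(ii)] if $g$ is not locally conformally flat, there are at least two with $0<I\le\Lambda(g)$.
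\end{itemize}
\end{thm}

The constant $4\pi$ is the energy of the catenoid. The next two statements give conditions under which the hypotheses hold.

\begin{pro}\label{tame}
A metric on $S^3$ is tame if it has positive sectional curvature, or if it admits no complete noncompact totally umbilic immersed surface. The metrics which admit no totally umbilic surface, even locally, contain an open and dense set in the $C^\infty$ topology.
\end{pro}

\begin{thm}\label{C1}
Let $g=g_0+h$ be smooth, with $|h|\le1/4$ and $|\nabla h|\le1/4$. Then $g$ is tame and $\Lambda(g)\le 29\pi/9$, so Theorem \ref{main} applies. If $|h|,|\nabla h|\le1/8$, the spheres it gives are embedded.
\end{thm}

In the setting of \cite{Mon}, every round sphere disjoint from the support of $h$ is critical. So the problem there is to find critical points of positive energy.

\begin{thm}\label{R3}
Let $h$ be a symmetric bilinear form on $\R^3$, rapidly decreasing with all its derivatives, such that
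\begin{equation}\label{hyp}
|h|\le\frac1{10},\qquad |\nabla h|\le\frac{1}{5(1+|x|^2)} .
\end{equation}
\begin{itemize}
\item[(i)] If $\delta+h$ is not locally conformally flat, then $(\R^3,\delta+h)$ contains at least two properly embedded conformal Willmore surfaces with $0<I\le4\pi/9$. Each is a sphere, or a plane which closes up smoothly at infinity.
\item[(ii)] Let $\mathcal U$ be the set of smooth $h$ supported in the closed unit ball with $|h|,|\nabla h|<1/10$. For all $h$ in a $C^\infty$-open and dense subset of $\mathcal U$, there are at least four closed embedded conformal Willmore spheres in $(\R^3,\delta+h)$ with $0<I\le4\pi/9$.
\end{itemize}
\end{thm}

Finally, the count in Theorem \ref{main} cannot be improved.

\begin{thm}\label{sharp}
For each $\Lambda\in(0,4\pi)$ there are metrics on $S^3$, arbitrarily $C^\infty$-close to $g_0$, which have exactly four conformal Willmore spheres with $I\le\Lambda$.
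\end{thm}

\begin{rem}\label{rem}
\begin{enumerate}
\item For every $h\in C_0^\infty(\R^3)$ the form $\e h$ satisfies \eqref{hyp} in an explicit range of $\e$, and no curvature assumption is made. Likewise Theorem \ref{C1} applies to $g_0+\e h$ for every smooth $h$, in a range which depends only on $\|h\|_{C^1}$. As $\e\to0$ the spheres in $S^3$ subconverge smoothly to standard spheres, possibly after dilation (Corollary \ref{cpt}(c)).
\item Theorem \ref{main} also applies far from $g_0$, for instance near a Berger sphere whose curvature is only $1/25$-pinched (Remark \ref{berger}).
\item The proofs in \cite{Mon} and \cite{CM} use the expansion $\frac\pi5|\mathring{Ric}|^2\rho^4+O(\rho^5)$ of the reduced functional at small radius \cite[Proposition 3.11]{Mon}. This expansion is incompatible with conformal invariance. Indeed, take a metric $e^{2u}\delta$ with $\mathring{Ric}(\bar p)\ne0$. All Euclidean spheres centred at $\bar p$ are totally umbilic, hence critical with $I=0$, and the small ones are small perturbations of geodesic spheres. The same example contradicts the non existence statement \cite[Theorem 1.4]{Mon}. We use neither result. In Lemma \ref{six} the leading order is $\rho^6$.
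\item We do not know whether the two hypotheses of Theorem \ref{main} can be removed, nor whether planes can be avoided in Theorem \ref{R3}(i) for every $h$.
\end{enumerate}
\end{rem}

The idea of the proof is to run the gradient flow of $I$ from all standard spheres at once. Below $4\pi$ the curvature can blow up only if the energy tends to zero. So the limit energy of each flow line is zero or a critical value. The oriented standard spheres, together with two points, form a sphere $S^4$ on which reversal of orientation is the antipodal map. If there were too few critical points, enclosed volumes would give an odd map from $S^4$ to $\R^4\setminus\{0\}$.

The blow-up analysis follows the strategy of Kuwert and Sch\"atzle in $\R^3$ (\cite{KS1}, \cite{KS2}). Flows of $\int H^2$ and $\int|A|^2$ in Riemannian manifolds were studied in \cite{Li}, \cite{MWW} and \cite{Ma}. The use of a geometric flow in Lusternik--Schnirelmann theory is modelled on Grayson \cite{Gr}. The topology behind the number four is the same as in Yau's problem on minimal spheres, see \cite{WZ}.

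Section \ref{s2} classifies the blow-up limits. Section \ref{s3} studies the flow and proves Proposition \ref{tame} and Theorem \ref{main}. Theorems \ref{C1} and \ref{R3} are proved in Section \ref{s4}, and Theorem \ref{sharp} in Section \ref{s5}.

\begin{center}{\bf Notations and conventions}\end{center}

1) For an immersion $f$ with unit normal $\nu$ we put $A(X,Y)=g(\nabla_XY,\nu)$. We write $\gamma$ for the induced metric, $|f|$ for the area, $K$ for the Gauss curvature and $\bar K$ for the ambient sectional curvature of the tangent plane. With $q:=|k_1-k_2|/2$ we have $I=\int q^2d\mu$. For a sphere, the Gauss equation and the Gauss--Bonnet theorem give
\begin{equation}\label{GB}
\int\Big(\frac{H^2}{4}+\bar K\Big)d\mu=4\pi+I(f).
\end{equation}

2) $Q(f):=\max\sum_{m=0}^3|\nabla^mA|^{1/(m+1)}$. Replacing $g$ by $\lambda^2g$ divides $Q$ by $\lambda$.

3) $|h|$ and $|\nabla h|$ are the maxima of $|h(X,Y)|$ and $|(\nabla_Xh)(Y,Z)|$ over unit vectors. Lengths and connection are those of the background metric, $g_0$ or $\delta$.

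4) Convergence of immersions is smooth and up to reparametrization. A \emph{ball} of $S^3$ is a closed $g_0$-ball of radius in $(0,\pi)$. The constant $C$ may change from line to line.

\section{A preliminary result: Willmore surfaces below the energy of the catenoid}\label{s2}

We use the following results on a complete connected oriented surface $f:\Sigma\to\R^3$.
\begin{itemize}
\item[(F1)] (Bryant \cite{Br}.) If $\Sigma=S^2$ and $f$ is Willmore, then $W(f)\in4\pi\Z$. So $f$ is a round sphere if $W(f)<8\pi$.
\item[(F2)] (Huber \cite{Hu}.) If $\int K^-<\infty$, then $K$ is integrable and $\Sigma$ is a closed surface minus finitely many points.
\item[(F3)] (White \cite{Wh}, M\"uller--\v Sver\'ak \cite{MS}.) If $\Sigma$ is noncompact and $\int|A|^2<\infty$, then $f$ is proper and each end has a positive integer multiplicity. The sum of the multiplicities is $\Theta=\lim_{R\to\infty}\mu(f^{-1}(B_R))/\pi R^2$, and $\int K=2\pi(\chi(\Sigma)-\Theta)\in4\pi\Z$.
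\item[(F4)] (Simon's monotonicity formula \cite{Si}, \cite[Appendix]{KS2}.) In the situation of (F3), no point has more than $\Theta+W(f)/4\pi$ preimages.
\item[(F5)] (Kuwert--Sch\"atzle \cite[Lemma 4.1]{KS2}.) Let $\Sigma$ be a noncompact properly embedded Willmore surface with $\int|A|^2<\infty$ and $\Theta<2$. Invert it in a point outside $\Sigma$ and add the image of $\infty$. The result is a smooth closed Willmore surface with Willmore functional $W(\Sigma)+4\pi$.
\end{itemize}
The next lemma adapts the argument of \cite[Section 5]{KS2}. It assumes no bound on the area or on $\int H^2$.

\begin{lem}\label{liou}
Let $f:\Sigma\to\R^3$ be a complete connected Willmore immersion with $I(f)<4\pi$. Suppose that every compact subdomain of $\Sigma$ embeds in $S^2$. Then $f$ is a plane or a round sphere.
\end{lem}

\begin{proof}
If $\Sigma$ is compact, then $\Sigma=S^2$ and $W=4\pi+I<8\pi$, so (F1) applies. Let $\Sigma$ be noncompact. Since $K=H^2/4-q^2\ge-q^2$, (F2) shows that $K$ is integrable and that $\Sigma$ is $S^2$ minus $l\geq1$ points. Then $|A|^2=2K+4q^2$ is integrable, and (F3) gives
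$$-4\pi<-I(f)\le\int K=2\pi(2-l-\Theta)\le0 .$$
As $\int K\in4\pi\Z$, we get $\int K=0$, $l=\Theta=1$ and $W(f)=I(f)<4\pi$. By (F4), $f$ is an embedding. By (F5) an inversion turns it into a Willmore sphere with $W<8\pi$, which is round. Hence $f$ is a plane.
\end{proof}

\section{The conformal Willmore functional on immersed spheres of $(S^3,g)$}\label{s3}

\subsection{The gradient flow}

The integrand $\bar K$ in \eqref{GB} depends only on the point and the tangent plane. So the first variation of $I$ in the direction $u\nu$ is $\int\E u\,d\mu$, with
$$\E=\tfrac12\Delta H+Hq^2+\mathcal R ,$$
where $\mathcal R$ is a universal sum of contractions of $Rm\otimes A$ and of $\nabla Rm$ with copies of $\nu$. A \emph{flow} is a smooth family of spheres $f_t$ with $\partial_tf=-\E\nu$. For normal graphs this is a quasilinear parabolic equation of order four. By the standard theory (\cite{HP}, \cite{MM}) each sphere generates a unique maximal flow, on an interval $[0,T)$. For $t<T$, the flows of nearby spheres exist on $[0,t]$ and depend continuously on the initial sphere in $C^\infty$.

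Along a flow $\frac{d}{dt}I=-\int\E^2d\mu$ and $\frac{d}{dt}|f_t|=\int H\E\,d\mu$. If $I\le4\pi$, then \eqref{GB} gives $\int H^2\le C(1+|f_t|)$. By the Cauchy--Schwarz inequality, for $s<t$,
\begin{equation}\label{area}
\Big|\sqrt{1+|f_t|}-\sqrt{1+|f_s|}\Big|\le C\sqrt{(t-s)\big(I(f_s)-I(f_t)\big)} .
\end{equation}
Here $C$ depends only on a curvature bound for $g$.

\begin{lem}\label{reg}
Let $g$ vary in a $C^\infty$-compact set of metrics and let $\lambda\ge1$. Suppose that a flow in $(S^3,\lambda^2g)$ has $Q\le L$ on $[t_0-\theta,t_0]$. Then $|\nabla^mA|\le C(m,L,\theta)$ at time $t_0$, for every $m$.
\end{lem}

\begin{proof}
The bound on $Q$ controls $\E$ and $\nabla\E$, hence also $\partial_tf$, $\nabla_t\nu=\nabla\E$ and $\partial_t\gamma=2\E A$. Fix $x_0\in S^2$ and take normal coordinates at $f_{t_0}(x_0)$ adapted to the tangent plane. For some $r=r(L,\theta)>0$, the sheet through $x_0$ is the graph of a function $u(y,t)$ on $\{|y|<r\}\times[t_0-r^4,t_0]$ with $\|u(\cdot,t)\|_{C^5}+|u_t|\le C$. This function solves a uniformly parabolic equation
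$$u_t+\tfrac12\gamma^{ij}\gamma^{kl}u_{ijkl}=b(y,u,Du,D^2u,D^3u),\qquad \gamma^{ij}=\gamma^{ij}(y,u,Du),$$
whose coefficient functions have uniform $C^\infty$ bounds. Interpolation between $C^0$ and $C^5$ gives $\|u(\cdot,t)-u(\cdot,s)\|_{C^4}\le C|t-s|^{1/5}$. So the coefficients, the right hand side and their first $y$-derivatives are uniformly H\"older continuous in $(y,t)$. Now differentiate the equation repeatedly in $y$ and apply the interior Schauder estimates \cite{Fr}.
\end{proof}

\subsection{Blow-up and compactness}

We recall a standard compactness property (compare \cite{La}). Consider pointed immersed spheres in smoothly converging pointed ambient manifolds of uniformly bounded geometry, with a uniform bound on each $|\nabla^mA|$. The bound on $A$ bounds the injectivity radius of $\gamma$ from below. By the Cheeger--Gromov and Arzel\`a--Ascoli theorems, a subsequence converges on compact sets to a complete connected immersed surface, whose compact subdomains embed in $S^2$. The limit is compact if the areas are bounded. If it is compact, the convergence is global.

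We say that spheres $f^j$ in $(S^3,g_j)$ \emph{shrink to a round point} if, for some $\lambda_j\to\infty$, they converge in the metrics $\lambda_j^2g_j$ to a round sphere of $\R^3$. Their energy, area and diameter then tend to zero.

\begin{pro}\label{blow}
Let $g_j\to g$ smoothly and $\Lambda<4\pi$. Let $f^j$ be flows for $g_j$ on $[0,T_j]$, with $0<T_j\le1$, such that
$$I(f^j_0)\le\Lambda,\qquad I(f^j_0)-I(f^j_{T_j})\to0,\qquad T_j^{1/4}Q(f^j_{T_j})\to\infty .$$
Then, along a subsequence, $f^j_{t_j}$ shrinks to a round point for some $t_j\le T_j$. Moreover $I(f^j_{T_j})+|f^j_{T_j}|\to0$.
\end{pro}

\begin{proof}
Let $t_j$ maximize $t^{1/4}Q(f^j_t)$ on $[0,T_j]$. Put $\lambda_j=Q(f^j_{t_j})$, and let $x_j\in S^2$ be a point where this value is attained. Then $\lambda_j^4t_j\to\infty$, $\lambda_j\to\infty$, and $Q\le2\lambda_j$ on $[t_j/2,t_j]$. In the metric $\lambda_j^2g_j$ and the time $s=\lambda_j^4(t-t_j)$ we obtain flows on $[-2,0]$ with $Q\le2$.

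By Lemma \ref{reg} all derivatives of $A$ are bounded for $s\in[-1,0]$. Hence so are $\nabla\E$ and $\partial_s\E$. The integral of $\E^2$ over space and time equals the drop of the energy, which tends to zero. It follows that $\sup|\E|\to0$ at $s=0$. Also $\mathcal R\to0$, because the ambient metrics become flat.

A pointed limit at $(x_j,0)$ is therefore a complete Willmore surface in $\R^3$ with $I\le\Lambda$. It has $Q=1$, so it is not a plane. By Lemma \ref{liou} it is a round sphere, and the convergence is global. Monotonicity of $I$ and \eqref{area} give $I(f^j_{T_j})+|f^j_{T_j}|\to0$ along the subsequence. The argument applies to every subsequence, so this holds for the whole sequence.
\end{proof}

\begin{cor}\label{cpt}
Let $\Lambda<4\pi$, and let all spheres below have $I\le\Lambda$.
\begin{itemize}
\item[(a)] If a flow has finite maximal time $T$, then $I(f_{t_j})+|f_{t_j}|\to0$ for some $t_j\to T$.
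\item[(b)] Let $g$ be tame, and let $f^j$ be flows on $[0,1]$ with $I(f^j_0)-I(f^j_1)\to0$. Along a subsequence, either $I(f^j_1)+|f^j_1|\to0$, or $f^j_1$ converges to a conformal Willmore sphere.
\item[(c)] Let $g_j\to g$ smoothly, and let $f^j$ be conformal Willmore spheres for $g_j$. Assume that their areas are bounded, or that $g_j=g$ is tame. Then a subsequence shrinks to a round point or converges to a conformal Willmore sphere for $g$.
\end{itemize}
\end{cor}

\begin{proof}
(a) If $Q$ were bounded, Lemma \ref{reg} would make $f_t$ converge to a smooth immersion as $t\to T$, and the flow would extend. So, given $s_j\uparrow T$, there are $t_j\in(s_j,T)$ with $(t_j-s_j)^{1/4}Q(f_{t_j})\ge j$. Apply Proposition \ref{blow} on $[s_j,t_j]$.

(b) Suppose that $Q(f^j_{T_j})\to\infty$ along a subsequence, for some $T_j\in[1/2,1]$. Then Proposition \ref{blow} and \eqref{area} give the first alternative. Otherwise Lemma \ref{reg} bounds all derivatives of $A$ on $[3/4,1]$, and $\sup|\E|\to0$ at time $1$ as in the previous proof. Tameness bounds the areas, and the second alternative follows.

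(c) Regard $f^j$ as a constant flow on $[0,1]$. If $Q(f^j)$ is unbounded use Proposition \ref{blow}. Otherwise use Lemma \ref{reg}.
\end{proof}

\subsection{Totally umbilic surfaces and area bounds}

The next two arguments have analogues for totally geodesic submanifolds: see \cite{MW} for generic non existence and \cite{BK} for the area bound.

\begin{lem}\label{jets}
In the space of $6$-jets of metrics at $0\in\R^3$ there is a closed semialgebraic set $Y$ of codimension at least $7$, invariant under changes of coordinates, which contains the jet of every metric having a totally umbilic surface through $0$.
\end{lem}

\begin{proof}
Let $Y_0$ be the set of jets for which, on some surface through $0$, the $5$-jet of $\mathring A$ at $0$ vanishes. Such a surface is the graph of a function $u$ over one of the three coordinate planes, with $u(0)=0$. The condition consists of $2\binom72=42$ algebraic equations in the $6$-jet of the metric and the $7$-jet of $u$. The latter has $\binom92-1=35$ parameters.

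These equations have independent differentials. Indeed, take coordinates in which the surface is $\{x^3=0\}$, and add $x^3\ell_{ij}(x^1,x^2)$ to $g_{ij}$ for $i,j\le2$. This leaves $\gamma$ unchanged and changes $A$ by a nowhere vanishing multiple of the arbitrary form $\ell$. So the solutions form a set of codimension $42$, and $Y_0$ is semialgebraic of codimension at least $42-35$. Its closure $Y$ has the same dimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
In positive curvature, \eqref{GB} bounds the area in terms of $I$.

Suppose that $g$ is not tame, and take a sequence as in the definition with areas tending to infinity. For fixed $R$, the intrinsic discs of radius $2R$ have uniformly bounded area. So the number of disjoint discs of radius $R$ tends to infinity, and one of them has energy tending to zero. By a diagonal argument some pointed limit is complete and totally umbilic. It is noncompact, since the areas diverge.

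Finally, since $7>3$, Thom's transversality theorem shows that the metrics whose $6$-jet avoids $Y$ at every point are dense. They form an open set because $Y$ is closed.
\end{proof}

\begin{lem}\label{three}
If $g$ is tame and not locally conformally flat, there are three balls such that no totally umbilic sphere meets all of them.
\end{lem}

\begin{proof}
Let $P=Ric-\frac R4g$. The Cotton--York tensor $\mathcal C$ is defined by $\mathcal C(X\times Y,Z)=(\nabla_XP)(Y,Z)-(\nabla_YP)(X,Z)$. It is symmetric and trace-free, and by assumption $\mathcal C_p\ne0$ at some point $p$.

On a surface with $A=\lambda\gamma$ we have $\nabla_X\nu=-\lambda X$, and the Codazzi equation reads $d\lambda=P(\nu,\cdot)$. The exterior derivative of this equation gives the first identity below. The second is the derivative of the first.
$$\mathcal C(\nu,\nu)=0,\qquad(\nabla_X\mathcal C)(\nu,\nu)=2\lambda\,\mathcal C(X,\nu)\quad\text{for }X\perp\nu .$$
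Consider the possible values of $(\nu,\lambda)$ at $p$. If $\mathcal C_p\nu\neq0$, then $\nu$ lies on the regular part of the curve $\{\mathcal C_p(\nu,\nu)=0\}$ in the unit sphere, and the choice $X=\mathcal C_p\nu$ expresses $\lambda$ as a smooth function of $\nu$. Otherwise $\nu$ is one of at most two unit vectors, since $\mathcal C_p$ has rank at least two. So $(\nu,\lambda)$ lies in the union of two one-dimensional manifolds.

Along a geodesic of the surface with velocity $X$ we have
$$\nabla_XX=\lambda|X|^2\nu,\qquad\nabla_X\nu=-\lambda X,\qquad\lambda'=P(\nu,X).$$
This system of ordinary differential equations does not refer to the surface. So the position at time $1$ is a fixed smooth function of the initial data $(\nu,\lambda,X)$, where $X\perp\nu$. Hence the pairs $(p',p'')$ which lie with $p$ on a totally umbilic sphere belong to a smooth image of a manifold of dimension $1+2+2=5$. This is a null set in $S^3\times S^3$. Choose $(p',p'')$ outside it, with $p,p',p''$ distinct. Small balls around these three points have the required property. Otherwise Corollary \ref{cpt}(c) would give a totally umbilic sphere through all three.
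\end{proof}

\subsection{Spheres of small energy and spheres of small area}

For each ball $B$ fix a smooth $3$-form $\omega_B$ supported in $B$, with integral $1$. Given a sphere $f$, choose an integral $3$-chain $c$ with $\partial c=f_*[S^2]$ and put
$$d_B(f):=\dist\Big(\int_c\omega_B,\Z\Big)\in[0,\tfrac12].$$
This does not depend on $c$ or on the orientation. If $f$ misses $B$ then $d_B(f)=0$, since $c$ can be chosen in $S^3\setminus B$. The isoperimetric inequality \cite{FF} gives $d_B(f)\le C|f|^{3/2}$. Along a flow, $|d_B(f_t)-d_B(f_0)|$ is at most
\begin{equation}\label{swept}
\Big|\int_{[0,t]\times S^2}f^*\omega_B\Big|\le C\int_0^t\!\!\int|\E|\,d\mu\,ds\le C\Big(t\,I(f_0)\sup_{s\le t}|f_s|\Big)^{1/2}.
\end{equation}

\begin{lem}\label{low}
Let $g$ be tame, and suppose that no totally umbilic sphere meets all of the balls $B_1,\dots,B_l$. Then there is $\kappa>0$ such that every sphere $f$ with $I(f)\le\kappa$ has $d_{B_i}(f)<1/2$ for some $i$.
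\end{lem}

\begin{proof}
Suppose that $I(f^j_0)\to0$ and $d_{B_i}(f^j_0)=1/2$ for all $i,j$. Consider the flows $f^j_t$. If $f^j$ exists on $[0,1]$, put $T_j=1$. Otherwise use Corollary \ref{cpt}(a) to choose $T_j<1$ with $|f^j_{T_j}|<1/j$. By Corollary \ref{cpt}(b), along a subsequence, either $|f^j_{T_j}|\to0$ or $f^j_{T_j}$ converges to a totally umbilic sphere. Such a sphere misses one of the balls. In both cases $|f^j_{T_j}|$ is bounded and $d_{B_i}(f^j_{T_j})\to0$ for some $i$. By \eqref{area} the areas are bounded on all of $[0,T_j]$. Then \eqref{swept} gives $d_{B_i}(f^j_0)\to0$, a contradiction.
\end{proof}

Small standard spheres look like ellipsoids in the metric $g$, so their energy need not be small. The flow makes it small in a short time.

\begin{lem}\label{small}
Let $f^j$ be maximal flows with $I(f^j_0)\le\Lambda<4\pi$ and $a_j:=|f^j_0|\to0$. Then $I(f^j_{t_j})\to0$ for some $t_j\to0$.
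\end{lem}

\begin{proof}
Choose integers $N=N_j\to\infty$ with $a_jN^N\to0$. For those $j$ for which the flow does not exist on $[0,a_jN^N]$, use Corollary \ref{cpt}(a). For the others there is $t_j=a_jN^i$, with $1\le i\le N$, such that the energy drops by at most $4\pi/N$ on $[t_j/N,t_j]$. Apply \eqref{area} on $[0,t_j/N]$ and on $[t_j/N,t_j]$. Since $a_j\le t_j/N\le1$, we get $|f^j_{t_j}|\le C\sqrt{t_j/N}$. On the other hand \eqref{GB} gives $4\pi\le(Q(f)^2+C)|f|$ for every sphere. Hence $t_j^{1/4}Q(f^j_{t_j})\to\infty$, and Proposition \ref{blow} applies on $[t_j/N,t_j]$.
\end{proof}

\subsection{Proof of the existence Theorem}

\begin{pro}\label{LS}
Let $g$ be tame with $\Lambda(g)<4\pi$. Suppose that no totally umbilic sphere meets all of the balls $B_1,\dots,B_l$, where $1\le l\le4$. Then one of the following holds:
\begin{itemize}
\item there are $5-l$ conformal Willmore spheres with different energies in $(0,\Lambda(g)]$;
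\item for some $c\in(0,\Lambda(g)]$, the union of the conformal Willmore spheres of energy $c$ is dense in $S^3$.
\end{itemize}
\end{pro}

\begin{proof}
Suppose that both fail. Let $c_1,\dots,c_m$ be the critical values in $(0,\Lambda(g)]$, so that $l+m\le4$.

Identify $(p,\rho)$ with $v=(p\sin\rho,\cos\rho)\in S^4\setminus\{P_+,P_-\}$, where $P_\pm=(0,\pm1)$. Let $\Omega_v$ be the ball with centre $p$ and radius $\rho$. Then $\Omega_{-v}$ is the closure of $S^3\setminus\Omega_v$. Let $f^v_t$, $0\le t<T_v$, be the maximal flow which starts at the inclusion of $\partial\Omega_v$. Note that $f^{-v}=f^v$. Put
$$e(v):=\lim_{t\to T_v}I(f^v_t)\le\Lambda(g).$$
If $e(v)>0$, then $T_v=\infty$ by Corollary \ref{cpt}(a). In that case $e(v)$ is one of the $c_i$, by Corollary \ref{cpt}(b) applied on the intervals $[j,j+1]$.

For a ball $B$ define, using the boundary orientation of $\partial\Omega_v$,
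$$V_B(v,t):=\int_{\Omega_v}\omega_B+\int_{[0,t]\times\partial\Omega_v}(f^v)^*\omega_B-\frac12 .$$
This function is continuous, and $V_B(-v,t)=-V_B(v,t)$. The two integrals together are the integral of $\omega_B$ over a chain bounded by $f^v_t$. Hence
\begin{equation}\label{Vd}
\dist\big(V_B(v,t)+\tfrac12,\Z\big)=d_B(f^v_t).
\end{equation}

\emph{Step 1: low energy.} Let $\kappa$ be given by Lemma \ref{low}. The set $\{e<\kappa\}$ is open. On it put $\tau(v):=\min\{t:I(f^v_t)\le\kappa\}$. For $t<\tau(v)$ we have $I(f_t^v)>\kappa$. For $t>\tau(v)$ we have $I(f^v_t)<\kappa$, since otherwise the flow would be stationary from $\tau(v)$ on, and $e(v)=\kappa$. Both inequalities persist for nearby $v$, so $\tau$ is continuous. It is also even.

By Lemma \ref{small}, the set $U:=\{e<\kappa\}\cup\{P_+,P_-\}$ is open, and $\tau(v)\to0$ as $v\to P_\pm$. By \eqref{area} and \eqref{swept}, $V_B(v,\tau(v))\to\mp1/2$ as $v\to P_\pm$. Therefore
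$$\Psi(v):=\big(V_{B_1}(v,\tau(v)),\dots,V_{B_l}(v,\tau(v))\big)$$
extends to a continuous odd map $U\to\R^l$. It has no zero, by \eqref{Vd} and Lemma \ref{low}. Put $\Psi_0(v)=\dist(v,S^4\setminus U)\Psi(v)/|\Psi(v)|$ on $U$ and $\Psi_0=0$ elsewhere. Here and below the distance from the empty set is $1$. The map $\Psi_0:S^4\to\R^l$ is continuous and odd, and has no zero in $U$.

\emph{Step 2: a critical level.} Fix $c=c_i$ and put $Z=\{e=c\}$. Choose a ball $B$ which meets no conformal Willmore sphere of energy $c$. By Corollary \ref{cpt}(b) there is $\eta>0$ with the following property: if a flow on $[0,1]$ satisfies $c\le I(f_1)\le I(f_0)<c+\eta$, then $f_1$ misses $B$.

Given $v\in Z$, choose $t_0$ with $I(f^v_{t_0})<c+\eta$. The same inequality holds for all $v'\in Z$ near $v$. For these $v'$, the sphere $f^{v'}_t$ misses $B$ for all $t\ge t_0+1$. By \eqref{Vd}, $V_B(v',t)$ then belongs to $\Z+\frac12$, so it equals $V_B(v',t_0+1)$. It follows that $\lim_{t\to\infty}V_B(v,t)$ is a locally constant odd function on $Z$ without zeros. Its sign splits $Z$ into disjoint relatively closed sets $Z^+$ and $Z^-=-Z^+$. The function
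$$\Psi_i(v):=\dist(v,Z^-)-\dist(v,Z^+)$$
is continuous and odd on $S^4$, and has no zero in $Z$.

\emph{Step 3.} The sets $U,\{e=c_1\},\dots,\{e=c_m\}$ cover $S^4$. So $(\Psi_0,\dots,\Psi_m):S^4\to\R^{l+m}$ is a continuous odd map without zeros. Since $l+m\le4$, this contradicts the Borsuk--Ulam theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A finite union of spheres is not dense. So either alternative of Proposition \ref{LS} gives at least $5-l$ conformal Willmore spheres with $0<I\le\Lambda(g)$. In (i) we can take $l=1$. In (ii) we can take $l=3$, by Lemma \ref{three}. If the hypothesis of (i) fails, there are infinitely many totally umbilic spheres, and these are critical points.
\end{proof}

\section{The conformal Willmore functional in $(S^3,g_0+h)$ and in $(\R^3,\delta+h)$}\label{s4}

\subsection{Comparison of the energies}

Let $b$ be a metric and $g=b+h$, with $|h|\le a<1$. On an immersed surface let $n$ and $\nu$ be the unit normals for $b$ and $g$, on the same side. Then $g(\nu,\cdot)=\vartheta\,b(n,\cdot)$ with $\sqrt{1-a}\le\vartheta\le\sqrt{1+a}$. The formula for the difference of two Levi-Civita connections gives
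\begin{equation}\label{AA}
A_g=\vartheta A_b+E,\qquad E(X,Y)=\tfrac12\big[(\nabla_Xh)(Y,\nu)+(\nabla_Yh)(X,\nu)-(\nabla_\nu h)(X,Y)\big].
\end{equation}

\begin{lem}\label{comp}
Put $\tilde q=q_g\sqrt{d\mu_g/d\mu_b}$ and
$$L=\frac{1+a}{1-a},\qquad\beta=\frac{a}{1-a}\frac{|H_b|}{2}+\frac{3(1+a)}{2(1-a)^2}|\nabla h| .$$
Then $\tilde q\le Lq_b+\beta$ and $q_b\le L\tilde q+\beta$.
\end{lem}

\begin{proof}
For a symmetric form $T$ on the tangent plane, let $[T]$ be half the oscillation of $T(X,X)$ over the $g$-unit circle. This is a seminorm, and
$$[A_g]=q_g,\qquad[b]\le\frac a{1-a^2},\qquad\frac{q_b}{1+a}\le[\mathring A_b]\le\frac{q_b}{1-a},\qquad[E]\le\frac{3|\nabla h|}{2(1-a)^{3/2}} .$$
Insert $A_b=\mathring A_b+\frac12H_b\,b$ in \eqref{AA}, and use the triangle inequality in both directions together with $1-a\le d\mu_g/d\mu_b\le1+a$.
\end{proof}

Write $I_0=I_{g_0}$. Suppose that $b$ is conformal to $g_0$ and that, for some $\sigma<1$,
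\begin{equation}\label{sigma}
\|\beta\|_{L^2(\mu_b)}\le\sigma\sqrt{4\pi+I_0}\quad\text{on every sphere.}
\end{equation}
Then Lemma \ref{comp} gives
\begin{equation}\label{cons}
\Lambda(g)\le4\pi\sigma^2,\qquad\sqrt{I_0}\le L\sqrt{I_g}+\sigma\sqrt{4\pi+I_0}.
\end{equation}
So a bound on $I_g$ bounds $I_0$. By \eqref{GB} the $g_0$-area is at most $4\pi+I_0$, and therefore $g$ is tame.

Assume in addition that $(L+\sqrt2)\sigma<1$. Then every sphere with $I_g\le4\pi\sigma^2$ is embedded. Indeed $I_0\ge4\pi$ would give $\sqrt{I_0}\le(L+\sqrt2)\sigma\sqrt{I_0}$, which is impossible. So $I_0<4\pi$, a stereographic image has $W<8\pi$, and \cite{LY} applies.

\subsection{Proof of the Theorems with explicit bounds}

\begin{proof}[Proof of Theorem \ref{C1}]
Take $b=g_0$ and $|h|,|\nabla h|\le a$. By the Cauchy--Schwarz inequality $\beta^2\le\sigma^2(H_b^2/4+1)$, where
$$\sigma^2=\frac{a^2}{(1-a)^2}+\frac{9a^2(1+a)^2}{4(1-a)^4}.$$
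So \eqref{sigma} follows from \eqref{GB}. For $a=1/4$ we get $\sigma^2=29/36$. For $a=1/8$ we get $\sigma^2=925/9604<1/9$ and $L+\sqrt2<3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{R3}]
Identify $S^3$ with $\R^3\cup\{\infty\}$, so that $g_0=\phi^2\delta$ with $\phi=2/(1+|x|^2)$. Since $h$ decreases rapidly, $g_h:=\phi^2(\delta+h)$ extends smoothly to $S^3$.

Take $b=\delta$ and $a=1/10$. By \eqref{hyp}, $\beta\le\frac19\frac{|H_\delta|}2+\frac{11}{54}\phi$. On a sphere in $\R^3$, both $\int H_\delta^2/4\,d\mu_\delta$ and $\int\phi^2d\mu_\delta$ are at most $4\pi+I_0$, by \eqref{GB}. So \eqref{sigma} holds with $\sigma=1/3$ for the spheres which avoid $\infty$. Any other sphere is a limit of rotated copies which avoid $\infty$, so \eqref{cons} holds for $g_h$ on all spheres. Moreover $L+\sqrt2<3$. Thus $g_h$ is tame, $\Lambda(g_h)\le4\pi/9$, and all spheres with $I\le4\pi/9$ are embedded and have $g_0$-area less than $8\pi$.

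Part (i) now follows from Theorem \ref{main}(ii) and conformal invariance, after removing the point $\infty$.

For (ii) we use Fort's argument on semicontinuous maps \cite{Fo}, and then we move the point at infinity. The set $\mathcal U$ is open in the Fr\'echet space $\mathcal X$ of smooth forms supported in the closed unit ball, and its elements satisfy \eqref{hyp}. Let $\mathcal K$ be the space of nonempty compact subsets of $S^3$, with the Hausdorff distance. Let $\mathcal D$ range over the closed balls of $\mathcal K$ with rational radius and centre in a fixed countable dense set. For $n\geq1$, let $Z(\mathcal D,n)$ be the set of $h\in\mathcal U$ such that $g_h$ has a conformal Willmore sphere with image in $\mathcal D$ and $1/n\le I\le4\pi/9$. By Corollary \ref{cpt}(c) this set is closed in $\mathcal U$, so its boundary is nowhere dense. The set of $h$ for which the $6$-jet of $\delta+h$ at $0$ lies in the set $Y$ of Lemma \ref{jets} is also closed and nowhere dense. By Baire's theorem, the forms $h$ outside all these nowhere dense sets are dense in $\mathcal U$.

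Fix such an $h$. No totally umbilic surface meets a certain neighbourhood of $0$. So Theorem \ref{main}(i) gives four distinct embedded conformal Willmore spheres $\Sigma_1,\dots,\Sigma_4$ for $g_h$, with $0<I\le4\pi/9$.

Let $m$ be a M\"obius transformation which preserves the unit ball. Write $m^*\delta=\Omega^2\delta$, and put $k^m=\Omega^{-2}m^*k$ for $k\in\mathcal X$. Then $k\mapsto k^m$ is a homeomorphism of $\mathcal X$, and $m$ is a conformal map from $(S^3,g_{k^m})$ to $(S^3,g_k)$. As $m$ ranges over a neighbourhood of the identity, $m(\infty)$ fills a neighbourhood of $\infty$. So we can choose $m$ such that $m(\infty)\notin\bigcup\Sigma_i$ and $h^m$ is as close to $h$ as we wish.

Choose pairwise disjoint $\mathcal D_i\ni\Sigma_i$, so small that none of their elements contains $m(\infty)$. For large $n$ we have $h\in\bigcap_iZ(\mathcal D_i,n)$. By the choice of $h$, this intersection contains an open neighbourhood $O$ of $h$. For $k\in O$, the map $m^{-1}$ sends the four corresponding spheres to conformal Willmore spheres for $g_{k^m}$ which avoid $\infty$. Thus the conclusion of (ii) holds on a neighbourhood of $h^m$. The union of all these neighbourhoods is open and dense.
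\end{proof}

\section{The conformal Willmore functional on perturbed standard spheres}\label{s5}

\subsection{The finite dimensional reduction}

Let $b$ be $g_0$ or $\delta$, let $S$ be a round sphere for $b$, and let $h$ be a symmetric form defined near $S$. Put
$$F_h(S):=\min\ \lim_{t\to0}t^{-2}I_{b+th}(S_t),$$
where the minimum is over the smooth deformations $S_t$ of $S$. This number is unchanged if $b$ and $h$ are multiplied by the same conformal factor. It is also unchanged if $\psi b+\mathcal L_Xb$ is added to $h$, for a function $\psi$ and a vector field $X$.

Let $T_S(h)$ be the derivative at $t=0$ of the tensor $\mathring A$ of $S$ in the metric $b+th$. A deformation with normal speed $w$ adds to it the trace-free Hessian $\mathring\nabla^2w$. Hence
$$F_h(S)=\frac12\int_S|T_S(h)^\perp|^2d\mu,$$
where $\perp$ denotes the component which is $L^2$-orthogonal to all trace-free Hessians. The following is the Lyapunov--Schmidt reduction of \cite{AM} and \cite{Mon}, localized near one sphere.

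\begin{lem}\label{red}
Let $h_j\to h$ smoothly near a round sphere $S_0$, and let $t_j\to0$ with $t_j\ne0$.
\begin{itemize}
\item[(a)] If conformal Willmore spheres for $b+t_jh_j$ converge to $S_0$, then $S_0$ is a critical point of $F_h$.
\item[(b)] If $S_0$ is a nondegenerate critical point of $F_h$, then a fixed $C^{4,\alpha}$-neighbourhood of $S_0$ contains exactly one conformal Willmore sphere for $b+t_jh_j$, for all large $j$. These spheres converge to $S_0$.
\end{itemize}
\end{lem}

\begin{proof}
Write the surfaces near $S_0$ as normal graphs. The round spheres form a four-dimensional manifold of graph functions $z$, whose tangent space at $0$ is $N=\ker\mathring\nabla^2$. Every small graph function is uniquely $z+w$ with $w\in N^\perp$. The second variation of $I_b$ at $S_0$ is $\int|\mathring\nabla^2w|^2$. Its operator is a multiple of $\Delta_{S^2}(\Delta_{S^2}+2)$, an isomorphism from $C^{4,\alpha}\cap N^\perp$ to $C^{0,\alpha}\cap N^\perp$.

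Let the form $k$ be small in $C^r$, with $r$ large. By the implicit function theorem there is a unique small $w(z,k)$ at which $w\mapsto I_{b+k}(z+w)$ is stationary on $N^\perp$, and $w(z,0)=0$. The critical points of $I_{b+k}$ near $S_0$ correspond bijectively to those of $\Phi(\cdot,k)$, where $\Phi(z,k):=I_{b+k}(z+w(z,k))$. The function $\Phi$ is nonnegative, is of class $C^5$ if $r$ is large, and vanishes for $k=0$.

The derivative of $w(z,th)$ at $t=0$ minimizes $\lim t^{-2}I_{b+th}(z+tw)$ over $w\in N^\perp$. Directions tangent to the round spheres do not affect this limit, so the minimum is $F_h(z)$. By Taylor's formula $t_j^{-2}\Phi(\cdot,t_jh_j)\to F_h$ in $C^2$. Both claims follow.
\end{proof}

\subsection{Expansion of the reduced functional}

From now on we regard $S^3$ as the group of unit quaternions.

\begin{lem}\label{six}
For every smooth $h$ on $S^3$ we have $F_h(S_{p,\rho})=\rho^6G_h(p,\rho)$, where $G_h$ is smooth up to $\rho=0$. Suppose that $G_h(p,0)>0$ for all $p$, and let $t_j\to0$ with $t_j\neq0$. Then no sequence of conformal Willmore spheres for $g_0+t_jh$ shrinks to a round point.
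\end{lem}

\begin{proof}
Use stereographic coordinates $x$ centred at $p$, chosen by left translation, in which $S_{p,\rho}=\{|x|=r\}$ with $r=2\tan(\rho/2)$. There $g_0+th$ is conformal to a metric $\delta+t\bar h$. A conformal factor $e^{2u}$, with $u$ a quadratic form in $x$, makes the Ricci tensor vanish at $0$. In dimension three the whole curvature tensor then vanishes at $0$. So in normal coordinates the new metric is $\delta+O(|x|^3)$.

Both changes can be chosen smooth in $(t,p)$ and trivial for $t=0$. The new metric is therefore $\delta+t\tilde h(t,p,x)$, where $\tilde h$ is smooth and $\tilde h=O(|x|^3)$. Moreover $\tilde h(0,p,\cdot)-\bar h$ has the form $\psi\delta+\mathcal L_X\delta$. The forms $h_{t,p,r}(x):=r^{-3}\tilde h(t,p,rx)$ are smooth up to $r=0$, and the invariance properties of $F$ give
$$F_h(S_{p,\rho})=r^6F_{h_{0,p,r}}(\{|x|=1\}).$$
This proves the first claim. The form $h_p:=h_{0,p,0}$ is homogeneous of degree three, so $F_{h_p}(\{|x|=R\})=R^6G_h(p,0)$.

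Suppose that critical spheres shrink to a round point. After passing to a subsequence there are $p_j\to p$ and $r_j\to0$ such that, in the above coordinates at $p_j$ dilated by $1/r_j$, they converge to $\{|x|=1\}$. They are critical for $\delta+t_jr_j^3h_{t_j,p_j,r_j}$. By Lemma \ref{red}(a) the unit sphere is critical for $F_{h_p}$. Differentiating in $R$ gives $G_h(p,0)=0$, a contradiction.
\end{proof}

Let $\xi(x)=x\mathbf i$ be the Hopf field. We identify vectors and covectors by $g_0$, write $X\odot Y=\frac12(X\otimes Y+Y\otimes X)$, and put
$$h_0=\xi\otimes\xi,\qquad\psi(x)=x_0^2-x_1^2+2x_2^2-2x_3^2 .$$

\begin{lem}\label{hopf}
We have
$$F_{h_0}(S_{p,\rho})=\frac{32\pi}{15}\sin^6\rho,\qquad\frac{d}{ds}\Big|_{s=0}F_{(1+s\psi)h_0}(S_{p,\pi/2})=-\frac{128\pi}{105}\psi(p).$$
\end{lem}

\begin{proof}
Parametrize $S=S_{p,\rho}$ by $x=p(\cos\rho+y\sin\rho)$, with $y$ in the unit sphere $S^2$ of imaginary quaternions. The outer normal is $n=\partial_\rho x$, and $A=-\cot\rho\,g_0$. By \eqref{AA}, $T_S(h)$ is the trace-free part of $\cot\rho\,h|_{TS}+E$, where $E$ is computed with $\nu=n$.

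Identify $T_xS$ with $y^\perp$ by left multiplication by $p$. Put $z=\langle y,\mathbf i\rangle$, $\zeta=\mathbf i-zy$ and $J=y\times\cdot\,$. Then $\zeta$ is the gradient of $z$ on $S^2$, and $|\zeta|^2=1-z^2$. Quaternion multiplication gives
$$\xi=zn+X,\qquad X=\cos\rho\,\zeta+\sin\rho\,J\zeta,\qquad\nabla_n\xi=JX .$$
Since $\nabla\xi$ is skew-symmetric, $E=-2X\odot JX$ for $h=h_0$. Let $T_1$ be the trace-free part of $\zeta\otimes\zeta$, and let $T_2=\zeta\odot J\zeta$. Then
$$T_S(h_0)=\cot\rho\,(\cos2\rho\,T_1+\sin2\rho\,T_2)-2(\cos2\rho\,T_2-\sin2\rho\,T_1).$$
The tensor $T_1$ is a multiple of $\mathring\nabla^2(z^2)$. The double divergence of $T_2$ is invariant under rotations about $\mathbf i$ and odd under reflections in planes containing $\mathbf i$, so it vanishes. Hence $T_S(h_0)^\perp=2\sin^2\rho\,T_2$. The first formula follows, because $|T_2|^2=\frac12(1-z^2)^2$ and $\int_{S^2}(1-z^2)^2=32\pi/15$.

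For $\rho=\pi/2$ we have $X=J\zeta$ and $T_S(h_0)=2T_2$. The tensor $T_S(\psi h_0)$ is the trace-free part of
$$2\psi T_2+z\,\nabla^S\psi\odot J\zeta-\tfrac12(\partial_n\psi)J\zeta\otimes J\zeta .$$
After an integration by parts, the derivative in the statement is
$$\int_S\langle2T_2,T_S(\psi h_0)\rangle=\int_S\Big[2\psi(1-z^2)^2+z(1-z^2)\langle\zeta,\nabla^S\psi\rangle\Big]=\int_{S^2}\psi(py)(1-z^2)(1+3z^2).$$
Expand the quadratic form $\psi(py)$ in the coordinates of $y$. The mixed terms integrate to zero. Since $\psi(x\mathbf i)=-\psi(x)$, we have $\psi(p\mathbf j)+\psi(p\mathbf k)=0$ and $\psi(p\mathbf i)=-\psi(p)$. What remains is $-\psi(p)\int_{S^2}z^2(1-z^2)(1+3z^2)=-\frac{128\pi}{105}\psi(p)$.
\end{proof}

\begin{rem}\label{berger}
For the Berger metric $g_0+\e h_0$, with $\e>-1$, the same computation is exact. Put $N=1+\e(1-z^2)$. Then $\gamma=g_0+\e X\otimes X$ and $A=\sqrt{(1+\e)/N}\,(-\cot\rho\,g_0-2\e X\odot JX)$. Hence
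$$I(S_{p,\rho})=4\pi(1+\e)\e^2\int_0^1(1-z^2)^2\Big(\frac{\cos^2\rho}{4N^{5/2}}+\frac{\sin^2\rho}{N^{3/2}}\Big)dz\le4\pi\e^2\Big(\frac{(3+\e)\cos^2\rho}{12(1+\e)}+\sin^2\rho\Big).$$
For $-6/7\le\e\le0$ this is at most $\frac{45}{49}\,4\pi$, and the sectional curvatures fill the interval $[1+\e,1-3\e]$. So Theorem \ref{main} applies to a $C^2$-neighbourhood of each of these metrics.
\end{rem}

\subsection{Proof of the optimality Theorem}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $h=(1+s\psi)h_0$ with $s\ne0$ small. The functions $F_h$ and $G_h$ are polynomials in $s$. By Lemmas \ref{six} and \ref{hopf}, for small $s$ we have $G_h(\cdot,0)>0$, and $\partial_\rho F_h>0$ for $0<\rho\le\pi/4$. Since $S_{p,\rho}=S_{-p,\pi-\rho}$, there are no critical points with $\rho\ge3\pi/4$ either.

On $[\pi/4,3\pi/4]$ the only critical point of $\sin^6\rho$ is the nondegenerate maximum $\pi/2$. So for each $p$ the equation $\partial_\rho F_h=0$ has a unique solution $\rho_s(p)=\pi/2+O(s)$, at which $\partial_\rho^2F_h<0$. Moreover
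$$F_h(S_{p,\rho_s(p)})=\frac{32\pi}{15}-\frac{128\pi}{105}\,s\,\psi(p)+O(s^2)\quad\text{in }C^2(S^3).$$
The quadratic form $\psi$ has distinct eigenvalues, so it has exactly eight critical points on $S^3$, all nondegenerate. Each standard sphere corresponds to two pairs $(p,\rho)$. Hence we can fix $s$ so that $F_h$ has exactly four critical points, all nondegenerate.

Let $t_j\to0$ with $t_j\ne0$. Lemma \ref{red}(b) gives four conformal Willmore spheres for $g_0+t_jh$, with energies tending to zero. Suppose that for infinitely many $j$ there is a fifth one, $f^j$, with $I\le\Lambda$. The areas of the $f^j$ are bounded, by \eqref{cons}. By Corollary \ref{cpt}(c) and Lemma \ref{six}, a subsequence converges to a conformal Willmore sphere for $g_0$ with $I\le\Lambda<4\pi$. By (F1) the limit is a standard sphere, and by Lemma \ref{red}(a) it is one of the four critical points of $F_h$. This contradicts the uniqueness in Lemma \ref{red}(b). So $g_0+th$ has the required property for all small $t\ne0$.
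\end{proof}

\begin{thebibliography}{MWW}

\bibitem[AM]{AM} A. Ambrosetti, A. Malchiodi, {\it Perturbation methods and semilinear elliptic problems on $\R^n$,} Birkh\"auser (2006).

\bibitem[BK]{BK} V. Bangert, E. Kuwert, {\it An area bound for surfaces in Riemannian manifolds,} J. Differential Geom.

\bibitem[Br]{Br} R. Bryant, {\it A duality theorem for Willmore surfaces,} J. Differential Geom. 20 (1984), 23--53.

\bibitem[CM]{CM} A. Carlotto, A. Mondino, {\it Existence of generalized totally umbilic 2-spheres in perturbed 3-spheres,} Int. Math. Res. Not. (2014); arXiv:1303.6345.

\bibitem[Chen]{Chen} B.Y. Chen, {\it Some conformal invariants of submanifolds and their applications,} Boll. Un. Mat. Ital. (4) 10 (1974), 380--385.

\bibitem[FF]{FF} H. Federer, W. Fleming, {\it Normal and integral currents,} Ann. of Math. 72 (1960), 458--520.

\bibitem[Fo]{Fo} M.K. Fort, {\it Points of continuity of semi-continuous functions,} Publ. Math. Debrecen 2 (1951), 100--102.

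\bibitem[Fr]{Fr} A. Friedman, {\it Interior estimates for parabolic systems of partial differential equations,} J. Math. Mech. 7 (1958), 393--417.

\bibitem[Gr]{Gr} M. Grayson, {\it Shortening embedded curves,} Ann. of Math. 129 (1989), 71--111.

\bibitem[Hu]{Hu} A. Huber, {\it On subharmonic functions and differential geometry in the large,} Comment. Math. Helv. 32 (1957), 13--72.

\bibitem[HP]{HP} G. Huisken, A. Polden, {\it Geometric evolution equations for hypersurfaces,} Lecture Notes in Math. 1713, Springer (1999), 45--84.

\bibitem[IMM]{IMM} N. Ikoma, A. Malchiodi, A. Mondino, {\it Foliation by area-constrained Willmore spheres near a non-degenerate critical point of the scalar curvature,} arXiv:1806.00390.

\bibitem[KMS]{KMS} E. Kuwert, A. Mondino, J. Schygulla, {\it Existence of immersed spheres minimizing curvature functionals in compact 3-manifolds,} Math. Ann. 359 (2014), 379--425.

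\bibitem[KS1]{KS1} E. Kuwert, R. Sch\"atzle, {\it The Willmore flow with small initial energy,} J. Differential Geom. 57 (2001), 409--441.

\bibitem[KS2]{KS2} E. Kuwert, R. Sch\"atzle, {\it Removability of point singularities of Willmore surfaces,} Ann. of Math. 160 (2004), 315--357.

\bibitem[La]{La} J. Langer, {\it A compactness theorem for surfaces with $L_p$-bounded second fundamental form,} Math. Ann. 270 (1985), 223--234.

\bibitem[LY]{LY} P. Li, S.T. Yau, {\it A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces,} Invent. Math. 69 (1982), 269--291.

\bibitem[Li]{Li} F. Link, {\it Gradient flow for the Willmore functional in Riemannian manifolds of bounded geometry,} Ph.D. thesis, Freiburg (2013); arXiv:1308.6055.

\bibitem[Ma]{Ma} A. Magni, {\it A convergence result for the gradient flow of $\int|A|^2$ in Riemannian manifolds,} arXiv:1405.2653.

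\bibitem[MM]{MM} C. Mantegazza, L. Martinazzi, {\it A note on quasilinear parabolic equations on manifolds,} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 857--874.

\bibitem[MWW]{MWW} J. Metzger, G. Wheeler, V.-M. Wheeler, {\it Willmore flow of surfaces in Riemannian spaces I: Concentration-compactness,} arXiv:1308.6024.

\bibitem[Mon]{Mon} A. Mondino, {\it The conformal Willmore functional: a perturbative approach,} arXiv:1010.4151 (statements are quoted from this version); J. Geom. Anal. 23 (2013), 764--811.

\bibitem[MR]{MR} A. Mondino, T. Rivi\`ere, {\it Willmore spheres in compact Riemannian manifolds,} Adv. Math. 232 (2013), 608--676.

\bibitem[MS]{MS} S. M\"uller, V. \v Sver\'ak, {\it On surfaces of finite total curvature,} J. Differential Geom. 42 (1995), 229--258.

\bibitem[MW]{MW} T. Murphy, F. Wilhelm, {\it Random manifolds have no totally geodesic submanifolds,} Michigan Math. J. 68 (2019), 323--335.

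\bibitem[Ro]{Ro} C.B. Rodrigues, {\it Bifurcations of the Clifford torus as Willmore surfaces in Berger spheres,} arXiv:2607.02468.

\bibitem[Si]{Si} L. Simon, {\it Existence of surfaces minimizing the Willmore functional,} Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem[WZ]{WZ} Z. Wang, X. Zhou, {\it Existence of four minimal spheres in $S^3$ with a bumpy metric,} arXiv:2305.08755.

\bibitem[Wei]{Wei} J.L. Weiner, {\it On a problem of Chen, Willmore, et al.,} Indiana Univ. Math. J. 27 (1978), 19--35.

\bibitem[Wh]{Wh} B. White, {\it Complete surfaces of finite total curvature,} J. Differential Geom. 26 (1987), 315--326.

\end{thebibliography}
\end{document}
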